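# Crystallization of freely rotating hard bodies in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a rigid body in $\mathbb R^3$, arbitrarily close to a cube, whose congruent copies form a fluid at low activity and a crystal on an interval of finite activities. The only interaction is exclusion. The crystal breaks both translation and rotation symmetry.

## I. Introduction

Classical particles in $\mathbb R^3$ with short-range forces are expected to freeze, choosing a lattice although the forces prefer no position or direction. Bowen, Lyons, Radin and Winkler [1,2] obtained a fluid/solid transition from exclusion alone, for a planar "zipper" molecule. Their solid is proved to occur at densities that force molecules to interlock exactly. Such configurations have measure zero, so this is a regime of infinite pressure. At finite pressure one does not expect positional order in the plane, and for hard disks it is impossible [3].

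The continuum transitions of [4–8] occur at finite pressure, but they concern demixing or a thermodynamic singularity and do not exhibit a crystal. Bowen, Michelen and Perkins [9] proved a transition for hard disks in the hyperbolic plane, by an argument that needs non-amenability. Crystalline order or elastic stability is known in models with a prescribed reference lattice [10,11], and in linearized models with dislocations [12,13].

Here we prove crystallization at finite pressure for one hard body that moves and rotates freely in $\mathbb R^3$. No lattice is built in, and vacancies, dislocations and grain boundaries are all allowed.

As in [1], the molecule is a solid block with a fringe. Let $G$ be the group of proper rigid motions and $O$ the group of 24 rotations of the cube $[-\frac12,\frac12]^3$. Add to the cube balls of small radius $t_0$ about the $O$-images of $(\frac12,0.1,0.05)$, the *knobs*. Remove balls of the same radius about the $O$-images of $(-\frac12,0.1,0.05)$, the *sockets*. The result is the *tile* $P$, whose translates by $\mathbb Z^3$ tile space.

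Let $f$ be the convolution of $1_P$ with a smooth radial probability density, positive exactly on a ball of radius $t_1\ll t_0$. The *core* consists of the points of $P$ at distance at least $3t_1$ from $\partial P$. The molecule $\mathcal K$ is the core together with a connected thicket of thin rods, scattered with density $f$. On average over fine displacements, the thickets of molecules at $g,g'\in G$ avoid each other with frequency $e^{-V(g,g')}$, where
$$V(g,g')=\beta\int f_gf_{g'},\qquad f_g=f\circ g^{-1},$$
and $\beta$ is a large constant. Exclusion thus produces an entropic elasticity.

We control this elasticity by block-spin renormalization, using the separation of small and large fields as in Balaban [14] and the first-order extraction of Brydges and Yau [15]. A fixed grid of blocks would destroy the Euclidean symmetry. We therefore put the block spins on random nets, in the spirit of random-lattice field theory [16].

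We work in the grand canonical ensemble. A *Gibbs measure* of activity $z$ is a law on packings by copies $g_i\mathcal K$ with the following property. Given the molecules centered outside a bounded region, those centered inside form a Poisson process on $G$, of intensity $z$ times Haar measure, conditioned on no overlap.

## II. Results

A *crystal* of spacing $s$ is an image of $s\mathbb Z^3$ under $G$, and its *cells* are its Voronoi cubes. A cell is *$\eta$-matched* if it contains exactly one molecule center, that center is within $\eta$ of the middle of the cell, and the molecule's axes are within angle $\eta$ of the cell's, modulo $O$.

**Theorem.** *For every $\eta>0$ there are numbers $0<z_1<z_2<\infty$ and a compact connected body $\mathcal K$, of volume at least $1-\eta$ and within Hausdorff distance $\eta$ of the unit cube, with the following properties.*

*(a) For $z<z_1$ the Gibbs measure is unique, and hence invariant under $G$.*

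*(b) For each $z\in[z_2,2z_2]$ there are $s\in(1-\eta,1+\eta)$ and a Gibbs measure $\mu$, invariant under $s\mathbb Z^3$, under which every cell of $s\mathbb Z^3$ is $\eta$-matched with probability at least $1-\eta$.*

**Corollary.** *For small $\eta$ the model has a fluid/solid transition at finite pressure. The measure $\mu$ can be chosen so that no rigid motion preserves it unless that motion preserves $s\mathbb Z^3$.*

*Proof of Theorem.* Part (a) is the standard low-activity result for a repulsive interaction of finite range [17, Ch. 4]. We prove (b) in nine steps. Steps 1 and 2 give the constructions, Steps 3–7 the induction over scales, Step 8 its start, and Step 9 the conclusion.

### 1. The tile and the molecule

Put $\mathcal H(x)=\frac\beta2\big(\sum_if_{g_i}(x)-1\big)^2$. Since $\int f=1$, for $N$ molecules on a torus we have
$$z^Ne^{-\sum_{i<j}V(g_i,g_j)}=\text{const}\cdot\tilde z^Ne^{-\int\mathcal H},\qquad z=\tilde z\,e^{\beta-\beta\|f\|_2^2/2}.\tag{1}$$
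We take $\tilde z\in[1,2]$.

**Lemma 1.** *Let $t_1$ be small. If $E=\beta^{-1}\int_{B(x,30)}\mathcal H$ is small, then near $B(x,5)$ the tiles $g_iP$ correspond bijectively to those of a congruent copy of the lattice tiling, each within $C\sqrt E$ of its partner. For infinitesimal motions $v_i$ of the tiles of this tiling, the integral of $(\sum v_i\cdot\nabla f_{g_i})^2$ near a face is at least $c|v_i-v_j|^2$, where $i,j$ share that face.*

*Proof.* Consider first an exact tiling of a large ball. The concave surface of a socket must be covered by a concentric knob of another tile. Disjointness then makes the two flat faces coplanar. The other three knobs on the second face lie over the first face, so they too must sit in sockets. This determines the second tile as the lattice neighbor of the first. Hence the tiling is locally the lattice tiling.

By compactness, for small $t_1$ and $E$ the tiles are within $t_0/100$ of such a tiling. Near the top of a knob with center $p$, lying in a socket with center $p'$,
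$$\sum f_{g_i}-1=\Theta(|\cdot-p|)-\Theta(|\cdot-p'|)$$
for a fixed smooth decreasing profile $\Theta$. This vanishes only if $p=p'$, and its derivative in $p'$ is injective there. So its $L^2$ norm is at least $c|p-p'|$. Three non-collinear knobs determine a relative motion, and both claims follow. □

Let $J(g,g')$ be the indicator that two molecules are disjoint. Let $I(g,g')$ be the indicator that neither core meets the support of the other molecule's $f$.

**Lemma 2.** *For every $\epsilon>0$ there is a compact connected $\mathcal K$, containing the core and lying within $2t_1$ of $P$, such that*
$$\Big|\iint(J-Ie^{-V})(g,g')\,\varphi(g)\varphi'(g')\,dg\,dg'\Big|\le\epsilon$$
*whenever $|\varphi|,|\varphi'|\le1$ are supported on motions with center in $B(0,10)$.*

*Proof.* Take $N$ independent segments of length $\lambda=N^{-1/10}$, with uniform directions and with midpoints of density $f$. Join each midpoint to a grid of mesh $N^{-1/3}$ covering the support of $f$. Thicken everything to radius $\theta$, where $\pi\theta\lambda^2N^2=\beta$, and add the core. For large $N$ this body is connected.

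The connecting wires consist of $O(N)$ segments of total length $O(N^{2/3})$. The relative translations for which a wire hits a wire or a rod therefore have measure
$$O(\theta N^{5/3}\lambda+\theta^2N^2\lambda+\theta^3N^2)=o(1).$$
For almost every relative position, the probability of a collision involving a core tends to $1-I$. Two rods at angle $\vartheta$ exclude a volume $4\theta\lambda^2\sin\vartheta+O(\theta^2\lambda)$. So the mean number of colliding pairs of rods tends to $V$.

Place four copies of the body independently, and count rod collisions along the edges of a 4-cycle. Consider pairs of collisions that share a rod. Those involving three rods have expected number $O(N^3\theta^2\lambda^4)=o(1)$, and those involving fewer have expected number $o(1)$ for generic positions. By the Chen–Stein theorem [18], the four counts are asymptotically independent Poisson variables.

Hence the expected integral of the product of $J-Ie^{-V}$ around the cycle tends to zero. By two applications of Cauchy–Schwarz, a constant times this integral bounds the fourth power of the quantity in the lemma. □

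### 2. Scales, nets and marks

At level $k\ge0$ we measure length in units of $L=L_k$, and set
$$M=L^\alpha,\quad r=M^\kappa,\quad \ell=r^{C_0},\quad R=\ell^2,\quad T=M^A,\quad \tau=T/\ell^4,\quad \gamma=\beta^{-1/2}L^{-3/2}.$$
Primes refer to the next level, with $L'=LM$. We choose, in this order, $C_0$ large, $\kappa$ small, $A$ large, $\alpha$ small, a smoothness order $n$ large, $\beta=L_0^{C_1}$ with $C_1$ large, and $L_0$ large. Exponents denoted by $C$ depend only on $P$ and $f$. We may thus assume
$$r^C\ll\ell,\quad \ell^C\le M^{1/100},\quad M^C\ll T,\quad T^C\le L^{1/1000},\quad T'\le rT,\quad r^{-n/10}\le1/L.$$
Multiplicative constants never depend on $L_0$ or $k$. A quantity is *moderate* if it is $O(T^C)$ and *negligible* if it is $O(T^C/L)$. We write $\simeq$ for equality up to a negligible error, and $D^t$ for the closed $t$-neighborhood of a set $D$. Fix a smooth radial probability density $\rho$, positive exactly on the open ball $B(0,\frac12)$.

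We work on a cubic torus whose side, in the original units, is an integer much larger than all the scales in use.

**Lemma 3.** *There is a $G$-invariant, finitely dependent point process whose points are at least 1 apart and which leaves no empty ball of radius 4. It has the same local law on all large tori.*

*Proof.* We use the stationary 1-dependent proper 4-coloring of $\mathbb Z$ of Holroyd and Liggett [19], by the method of [19,20]. Start from a dense Poisson process and delete each point having another within $2^{-m}$, with $m$ very large. For $j=m-1,\dots,0$ we pass to a maximal $2^{-j}$-separated subset, as follows.

The graph joining points closer than $2^{-j}$ has bounded degree. Give the points independent uniform labels and orient each edge toward the larger label. Classify the edges by their rank, in label order, at each endpoint. Each class is a union of disjoint directed paths, which we color independently. The product of these colorings is a proper coloring with boundedly many colors. Select points greedily, one color at a time.

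Stage $j$ has dependence range $C2^{-j}$ and enlarges gaps by at most $2^{-j}$. Both are summable. Take a subsequential weak limit as the initial intensity tends to infinity. □

The *net* at each level is an independent copy of this process, scaled by $1/r$. Its points $x_i$ are called *markers*.

We give the markers quadrature weights. Let $\rho_*$ be $\rho$ rescaled to a radius that is a large constant times $1/r$, and let $V_i$ be the Voronoi volume of $x_i$. For each $x$, choose the polynomial $p_x$ of degree $n$ for which the numbers $\phi_i(x)=V_i\rho_*(x_i-x)p_x(x_i)$ integrate polynomials of degree $n$ exactly as $\rho_*(\cdot-x)$ does. Then $|p_x-1|\le\frac12$ on the support of $\rho_*(\cdot-x)$. The weights $w_i=\int\phi_i$ are local, covariant and comparable to $r^{-3}$. By Taylor's theorem, weighted sums of the smooth kernels used below equal their integrals up to negligible errors.

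Each marker carries a *mark* $y_i$, which is a crystal of spacing $s_k$ in the original units. Marks of different spacings are identified by dilation about $x_i$. For $\psi=(u,\omega)\in\mathbb R^6$, let $E_x(\psi)$ be the motion that rotates about $x$ by the vector $\gamma\omega$ and then translates by $\gamma u$. A crystal $g$ gives a *chart*:
$$y_i=E_{x_i}(\psi_i)\,g,\qquad|\psi_i|\le\gamma^{-1/6}.$$
Outside the chart we put $|\psi_i|=\infty$. Marks are integrated against the invariant measure that equals $(w_i/2\pi)^3d\psi_i$ at the origin of a chart.

A moderate change of chart changes moderate coordinates by a *rigid field* $(b+c\times x,\,c)$, up to a negligible error. Define
$$e_x=\inf_g\sum_{|x_i-x|\le r}w_i|\psi_i|^2,\qquad \mathcal B=\{x:e_x\ge T\}.$$
Points of $\mathcal B$ are *bad*. Local quantities at other points $x$ are computed in the chart, and the axes, of the mark nearest to $x$.

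### 3. The inductive hypothesis

Let $Ku=(\rho*u,\frac12\operatorname{curl}\rho*u)$, and let $\varepsilon(u)$ be the symmetrized gradient. For an elastic tensor $\mathsf C$, let $\mathcal L_{\mathsf C}$ be the operator of the form $\int\mathsf C[\varepsilon(u)]$, and put $H_{\mathsf C}=(\mathcal L_{\mathsf C}+K^*K)^{-1}K^*$. Let $\mathfrak B$ be the space $C^3(B(0,1);\mathbb R^3)$ modulo infinitesimal rigid motions.

Given a kernel $H$, put $u=\sum_{|x_i-x|\le r}w_iH(\cdot-x_i)\psi_i$ and
$$a^0_x=\tfrac12\sum_iw_i\rho(x_i-x)|\psi_i-Ku(x_i)|^2+\tfrac12\mathsf C[\varepsilon(u)(x)],\qquad a_x=a_x^0+q_x+F_x.$$
Here $q_x=q(u(x+\cdot))$ and $F_x=F(u(x+\cdot))$. Let $h_x=\tau$ on $\mathcal B^\ell$ and $h_x=a_x$ elsewhere. The hypothesis at level $k$ has three parts.

**(H1)** $\mathsf C$ is $O$-invariant, with eigenvalues in a fixed compact subset of $(0,\infty)$. $H$ is $O$-equivariant, and $HK$ is the identity on affine fields. The derivatives of order at most $n$ of the symbol of $H-H_{\mathsf C}$ are bounded by $(1+|\xi|)^{-n}$.

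**(H2)** $q$ is a quadratic form and $F$ a $C^3$ function on $\mathfrak B$, both $O$-invariant. They satisfy $F(0)=0$, $D^2F(0)=0$ and
$$\|q\|\le M^{-1/2},\qquad\|DF(0)\|\le L^{-0.09},\qquad\sup\|D^3F\|\le L^{-0.1}.$$
Moreover $DF(0)$ vanishes on affine fields.

**(H3)** Relative to the law of the net and the invariant measures on marks, the marked net has density
$$\text{const}\cdot e^{-\int h_xdx}\,\Xi(y),\qquad \Xi(y)=\sum_m\frac1{m!}\int\prod_{j=1}^m\mathcal P(dX_j;y).\tag{2}$$
The integral runs over disjoint compact connected sets $X_j$, called *polymers*, that together cover $\mathcal B$. The signed measure $\mathcal P$ is local: its restriction to polymers inside an open set depends only on the marked net in that set. For polymers much smaller than the torus it is $G$-covariant and independent of the torus. With $|X|$ the least number of balls of radius $R$ covering $X$,
$$\|\mathcal P\|:=\sup_{x,y}\int_{X\cap B(x,R)\ne\emptyset}e^{|X|}\,|\mathcal P|(dX;y)\le L^{-0.15}.$$

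By (H1) and (H2), a moderate change of chart changes $a_x$ negligibly. So does truncating any of the kernels at distance $r$.

**Lemma 4.** *For a moderate field $\psi$ and $r\le t\le\ell M$, some rigid field $\varrho$ satisfies, up to a negligible error,*
$$\operatorname*{avg}_{B(x,t)}|\psi-\varrho|\le r^Ct\operatorname*{avg}_{B(x,3t)}\sqrt{a^0}.$$

*Proof.* On a ball of radius $t$, the $L^1$ distance of $u$ from the rigid motions is at most $Ct\|\varepsilon(u)\|_{L^1}$. This is the Korn–Poincaré inequality [21]. Apply it to $u=H\psi$, and then apply $K$. The first term of $a^0$ controls $\psi-Ku$. □

Let $\hat h\ge0$ be $h$ with $q$ and $F$ deleted. Taking $t=r$ gives $e_x\le r^C\int_{B(x,3r)}a^0$ away from $\mathcal B$. Also $|q_x|\le M^{-1/2}r^Ce_x$. Hence, with negligible errors per unit volume,
$$\int_{D\setminus\mathcal B^\ell}|q_x|\le M^{-1/3}\int_{D^{3r}}\hat h.\tag{3}$$

*Regrouping.* We shall produce polymers in the following standard way. Consider a sum over finite families of *objects*, each a compact connected set with a signed weight, in which constraints link only objects that intersect. Merging intersecting objects gives a sum over disjoint polymers. Some objects may be compulsory, and this gives the covering condition in (2).

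If each object and its weight are determined by a finitely dependent random field well inside the object, then the expectation factorizes over the polymers. Tile space by cubes of side about $R$. Suppose that the objects meeting exactly a given set of $N$ cubes have total absolute weight at most $\vartheta e^{-bN}$, with $b$ a large constant and $\vartheta$ small. Summing over spanning trees, polymers made of one object contribute at most $C\vartheta$ to the norm. Those made of several contribute at most $C\vartheta^2$.

### 4. The next level and its Gaussian part

From now through Step 7, positions are in the new units unless stated otherwise. For a field $\psi$ on the old markers let
$$K_M\psi(x)=M^{-3}\sum_iw_iK(x-x_i)\,M^{1/2}u_i.$$
The factor $M^{1/2}$ converts old displacement coordinates into new ones.

We define the *signal* at $x$. Among the old markers in $B(x,1)$, take the one nearest to $x$ in whose chart at least half the weight in that ball has $|\psi_i|\le M^{2.1}\sqrt T$. In that chart, replace by zero every $\psi_i$ larger than $rM^{2.1}\sqrt T$. The signal is the crystal with new coordinates $K_M\psi(x)$.

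If there is no bad point nearby, chaining the local charts bounds all coordinates by $\ell^CM^2\sqrt T$. Nothing is then discarded, and the signal is $\simeq K_M\psi$ in every nearby chart.

The new mark $y'_j$ is drawn in the chart of the signal at $x_j$, with density proportional to $e^{-w'_j|\psi|^2/2}$ on $|\psi|\le T'^2$. If no reference marker exists, it is drawn uniformly. Spread the nonnegative exponent of this kernel with $\rho(x_j-x)$ into a density $n_x$. Up to a factor $\simeq1$ for each new marker, the density of $y'$ is
$$\text{const}\cdot\mathbb E_{\rm net}\int e^{-\int\mathfrak h_xdx}\,\Xi(y)\,dy,\qquad\mathfrak h_x=M^3h_{Mx}+n_x.\tag{4}$$

The new spacing is fixed in Step 7 by a formula that does not involve $y'$. It differs from the old one by a factor $1+O(\gamma')$, which changes $\sqrt{e'_x}$ by at most $r^C$. Until then we read new marks with the old spacing, except in the definition of $\mathcal B'$.

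In the next lemma we use one chart and replace sums by integrals. Let $\mathsf A(\xi)$ be the symbol, in old units, for which $\int(a^0+q)=\frac12\langle\psi,\mathsf A\psi\rangle$. Define $\mathsf C'$ by $\frac12\mathsf C'[\varepsilon(v)]=(a^0+q)(Kv)$ for affine $v$. Then $|\mathsf C'-\mathsf C|\le CM^{-1/2}$, which is summable over the levels.

**Lemma 5.** *(a) The minimizer of $\frac12\langle\psi,\mathsf A\psi\rangle+\frac12\|\psi'-K_M\psi\|^2$ is $\bar\psi=(\bar u,\Omega\bar u)$, where $\Omega(\xi)=\frac i2\xi\times{}+O(|\xi|^2)$ and $U:=M^{1/2}\bar u(M\cdot)=H'\psi'$. The pair $\mathsf C',H'$ satisfies (H1).*

*(b) Let $\mathsf A_*$ be the Hessian of this functional. The kernel $\mathsf b$ of $-\frac12\log\mathsf A_*$ has $n/2$ bounded derivatives. In old units it is bounded by $C(1+|x|)^{-3}(1+|x|/M)^{-n/2}$, and $\|\mathsf b\|_1\le C\log M$ with $C$ independent of $n$.*

*Proof.* The two squares in $a^0$ show that $\mathsf A$ is comparable to $\operatorname{diag}(\min(|\xi|^2,1),1)$. The term $q$ is too small to change this.

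Consider a plane wave of amplitude $(u,\frac i2\xi\times u+w)$. Modulo rigid fields and higher orders, it is an affine field plus the constant field $(0,w)$. By $O$-invariance, a strain does not couple to the vector $w$. So the form equals
$$\mathcal L_{\mathsf C'}(\xi)[u]+c|w|^2+O\big(|\xi|(|\xi||u|+|w|)^2\big),\qquad c>0.$$
Minimizing over $w$ gives the stated $\Omega$, and a reduced symbol $\mathsf S(\xi)=\mathcal L_{\mathsf C'}(\xi)+O(|\xi|^3)$. Thus
$$H'=\big(M^2\mathsf S(\xi/M)+K^*K\big)^{-1}K^*.$$
The inverse is uniformly bounded, and $H'K=1+O(|\xi|^2)$. For $|\xi|\le M$, the difference $M^2\mathsf S(\xi/M)-\mathcal L_{\mathsf C'}(\xi)$ and its first $n$ derivatives are $O(M^{-1}(1+|\xi|)^3)$. Since the symbol of $K$ decays rapidly, (a) follows.

The Hessian is $\mathsf A+M^{-2}(K^*K)(M\xi)$, with the second term in the $u$ block. Put $m=M^{-1}+|\xi|$. For $|\xi|\le1$ the Hessian is comparable to $\operatorname{diag}(m^2,1)$, and its derivatives of order $j$ lie between $\pm Cm^{-j}\mathsf A_*$. The resolvent formula for the logarithm then bounds the derivatives of $\log\mathsf A_*$ of order $j\ge1$ by $Cm^{-j}$. For large $\xi$, the symbol $\mathsf A_*-1$ and its derivatives are $O(|\xi|^{6-n})$. A dyadic decomposition gives (b). The $L^1$ bound uses only derivatives of low order. □

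Off $\mathcal B'$, the field $\bar\psi$, computed in the local chart, defines a *background* mark at each old marker. Let $\zeta_i$ be the coordinates of $y_i$ relative to its background. On $\mathcal G=\{x:\operatorname{dist}(x,\mathcal B')>3r'\}$, expand
$$M^3(a^0+q)_{Mx}(\bar\psi+\zeta)+\tfrac12\sum_jw'_j\rho(x_j-x)|\psi'_j-K_M(\bar\psi+\zeta)(x_j)|^2=\bar a_x+\Lambda_x(\zeta)+Q_x(\zeta).\tag{5}$$
Here $\Lambda$ is linear and $Q$ is quadratic.

For $U\in\mathfrak B$ we define an old field $\iota U$. Take the representative with $U(0)=\operatorname{curl}U(0)=0$. Multiply it by a radial cutoff equal to 1 on $B(0,\frac34)$, rescale it to $\bar u$, and append $\Omega\bar u$. Near $x$, the background is $\simeq\iota(U(x+\cdot))$ plus a rigid field. Taylor's theorem gives
$$\bar a_x\simeq\tfrac12\sum_jw'_j\rho(x_j-x)|\psi'_j-KU(x_j)|^2+\tfrac12\mathsf C'[\varepsilon(U)(x)]+q_1(U(x+\cdot)),\tag{6}$$
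where $q_1$ is an $O$-invariant quadratic form with $\|q_1\|\le r^C/M$.

### 5. The fluctuation integral

We parametrize the marks within coordinate distance $T$ of the background by $\zeta_i$. Every other mark, including those at markers in $\mathcal B'$, is represented by an independent uniform auxiliary mark, together with a dummy variable $\zeta_i$ uniform on $T<|\zeta_i|\le2T$. This is an exact change of variables. It introduces one factor per marker, which is $\simeq1$ in the first case and at most $e^M$ in the second. The factor is zero for values of the variables not just described.

For old markers in $\mathcal G$ at distance at most $r'$, let
$$B_{ij}=\sqrt{w_iw_j}\;\mathsf b\big(M(x_i-x_j)\big),$$
using the axes of the new mark nearest to their midpoint. Let $B_{ij}=0$ otherwise. The row and column sums of $|B|$ are at most $C\log M$. Put
$$\mathcal T=\sum_{m\le r'}B^m/m!,\qquad\zeta_i=w_i^{-1/2}(\mathcal T\chi)_i.$$
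The matrix $\mathcal T$ has range $r'^2$, and $\|\mathcal T^{\pm1}\|_{\infty\to\infty}\le M^C$. The integrand therefore vanishes unless every $|\chi_i|\le T^2$. We write the integral as an expectation over independent standard Gaussians $\chi_i$, conditioned on this bound.

The truncated exponential series is within a factor 2 of $e^z$ for $|z|\le r'/10$. Cauchy's estimate gives
$$\log\det\mathcal T=\operatorname{Tr}B+\sum_{m>r'}c_m\operatorname{Tr}B^m,\qquad|c_m|\le(10/r')^m.$$
We expand the last traces as sums over closed paths of markers.

By the Euler–Lagrange equation for $\bar\psi$, Lemma 5(b) and quadrature,
$$\int_{\mathcal G}(\Lambda_x+Q_x)(\zeta)\,dx-\tfrac12|\chi|^2=\sum_ib_i(\chi).\tag{7}$$
Here $b_i$ collects its share of the monomials containing $\chi_i$. Its coefficients are negligible when $x_i$ is farther than $r'^3$ from $\mathcal B'$. Indeed, near such a marker one chart suffices, $\int\Lambda$ vanishes, and $\mathcal T$ represents $\mathsf A_*^{-1/2}$, all up to negligible errors.

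Let $h^\circ=\tau'$ on $(\mathcal B')^{\ell'}$ and $h^\circ=\bar a$ elsewhere. Factor $e^{-\int h^\circ}$ out of (4). What remains is the expectation of $\Xi\,e^{-\int\Delta}$ times the exponential of the path sum, where
$$\Delta_x=\mathfrak h_x-h^\circ_x-1_{\mathcal G}(\Lambda_x+Q_x)+\text{(marker terms)}.$$
The marker terms are the $b_i$, the logarithms of the normalizing factors, and $-\operatorname{Tr}B$, all spread with $\rho$. Far from $\mathcal B'$ the trace has density $\simeq$ a constant, and we subtract that constant everywhere. The range of $\Delta_x$ is less than $R'/10$.

Call *trouble* the set $\mathcal D$ consisting of $\mathcal B'$, the old bad points, and the markers with $|\zeta_i|>T$. Let $\mathcal D_0=\mathcal D^{R'/2}$. By (5) and (7),
$$\Delta_x\simeq M^3F_{Mx}=O(L^{-0.09}T^C)\qquad(x\notin\mathcal D_0).\tag{8}$$

For a component $\mathcal C$ of $\mathcal D^{2R'}$, let $W_{\mathcal C}$ be $\exp(-\int_{\mathcal C\cap\mathcal D_0}\Delta)$ times the indicator that the old polymers cover the old bad points in $\mathcal C$. Components meeting $\mathcal B'$ are compulsory. For the others we write $W_{\mathcal C}=1+(W_{\mathcal C}-1)$. Expanding these factors and the remaining exponentials gives four kinds of object.

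1. Points $x\notin\mathcal D_0$, with weight $-\Delta_xdx$ and support $B(x,R')$.
2. Old polymers $X$. If $\operatorname{diam}X\le\frac1{10}$, the support is $B(o(X),R')$, where $o(X)$ is the center of the smallest ball containing $X$. Otherwise it is $X^{R'}$.
3. Closed paths, supported on the $R'$-neighborhood of the path.
4. Components $\mathcal C$, supported on $\mathcal C^{3R'}$.

Points and small old polymers satisfy the regrouping bound with $\vartheta=L^{-0.085}$. Paths satisfy it with negligible $\vartheta$. So do large old polymers, because one that meets $N$ new cubes has $|X|\ge cM^{1/2}N$. It remains to bound the components.

### 6. The cost of defects

**Lemma 6.** *Let the support of $\mathcal C$ meet $N$ cubes of side $R'$. Let $\chi^{\mathcal C}$ equal $\chi$ on the markers within $R'$ of $\mathcal D\cap\mathcal C$, and zero elsewhere. Then*
$$|W_{\mathcal C}|\le\exp\big(\tfrac12|\chi^{\mathcal C}|^2-TN/M^C\big).$$
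*If $\mathcal C$ is not compulsory, the right side is at least 1.*

*Proof.* Far from $\mathcal B'$, the background has old energy at most $r^CT'/M^3\ll T$. Trouble there requires $|\zeta_i|\ge\sqrt T/r^C$ at a nearby marker, and hence $|\chi_j|\ge\sqrt T/M^C$ nearby. This proves the second assertion.

*Reduction.* We may assume that $W_{\mathcal C}\ne0$. Then $\mathfrak h$ is moderate on $\mathcal C\cap\mathcal D_0$. Let $\zeta^{\mathcal C}$ be the field produced by $\chi^{\mathcal C}$; it agrees with $\zeta$ near $\mathcal C\cap\mathcal D_0$. On $\mathcal C\setminus\mathcal D_0$, redefine $\mathfrak h$ to be (5) evaluated at $\zeta^{\mathcal C}$. Applying (7) to $\chi^{\mathcal C}$ gives
$$-\log W_{\mathcal C}+\tfrac12|\chi^{\mathcal C}|^2\ge\int_{\mathcal C}(\mathfrak h-h^\circ)-M^CN.$$
It suffices to show that this integral is at least $\ell^{-C}TN$.

Let $\hat{\mathfrak h}\ge0$ be $\mathfrak h$ with $q$ and $F$ deleted. We have $\int_{\mathcal C}|h^\circ|\le\ell^CTN$. So by (3) we are done unless
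$$\int_{\mathcal C}\hat{\mathfrak h}\le M^{1/20}TN,\tag{9}$$
which we now assume. Call an error *harmless* if its integral over $\mathcal C$ is $O(M^{-1/5}TN)$. By (3) and (9), the terms $q$ and $F$ are harmless.

Call a trouble point $x\in\mathcal C$ *heavy* if $\int_{B(x,10r')}\hat{\mathfrak h}\ge\ell'^4T'$. Let $\mathcal Z$ be the union of $\mathcal B'\cap\mathcal C$ and the heavy points.

*Filling holes.* Around a trouble point that is not heavy, the old set $\mathcal B^\ell$ has old volume at most $\ell^C$. Working in old units and away from the heavy points, cover $\mathcal B^{3\ell}$ by balls of radius $4\ell$ with $\ell$-separated centers in $\mathcal B$. Repeatedly replace two intersecting balls by one that contains both and whose radius is at most the sum of theirs. This ends with disjoint *holes* of radius at most $\ell^C$, and at most $\ell^C$ of them lie in any new unit ball.

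The boundary sphere of a hole is far from $\mathcal B$. So the marks along it are within $\ell^C\sqrt T$ of a single crystal. Replace all marks inside the hole by this crystal. The filled marks have local energy at most $\ell^CT$. On a ball of new radius $5r'$ they lie in one chart, with coordinates $\tilde\psi$ bounded by $\ell^CM^2\sqrt T$.

The reference marker used for the signal is close to half of these marks. Its chart therefore differs from this one by a rigid field of size $O(M^{2.1}\sqrt T)$, and no mark outside the holes is discarded. Hence the signal differs from $K_M\tilde\psi$ by at most
$$M^{1/2}\cdot\ell^CM^{-3}\cdot rM^{2.1}\sqrt T\le M^{-1/3}\sqrt T.\tag{10}$$

In $\mathcal G$, let $\tilde\zeta$ equal $\zeta^{\mathcal C}$ outside the holes, and let it be the coordinates of the filled marks inside them. Near a trouble point that is not heavy, $n_x\le\ell^CT$, and so $|\tilde\zeta|\le M^C\sqrt T<T$. It follows that all trouble outside $\mathcal Z^{20r'}$ lies within distance 1 of an old bad point.

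Now apply Lemma 4 with $t$ of order $r'M$. The holes contribute only $\ell^CM^{-3/2}\sqrt T$ to the average of $\sqrt{M^3a^0}$. Using (10), at points $x$ farther than $10r'$ from the heavy points we obtain
$$e'_x+1_{\mathcal G}(x)\Big(M^{1/2}\operatorname*{avg}_{B(x,2)}|\tilde\zeta|\Big)^2\le r^C\int_{B(x,8r')}\hat{\mathfrak h}+M^{-1/2}T.\tag{11}$$
For the first term, $\psi'$ is $K_M\tilde\psi$ plus an error controlled by $n$ and (10). For the second, Lemma 4 controls $\tilde\zeta$ modulo a rigid field. That rigid field is controlled by $K_M\tilde\zeta$, and hence by $n$ and $e'$.

*Choosing a boundary.* Let $N_1$ be the largest number of $40r'$-separated points in $\mathcal Z$, and $N_2$ the same number for the heavy points. Put $\mathcal E(t)=\int_{\mathcal Z^t}\hat{\mathfrak h}$. By (11) and the definition of heavy points,
$$\mathcal E(20r')\ge\max\big(r^{-C}T'N_1,\ \ell'^4T'N_2\big),\qquad\mathcal E(\ell')\le T^CN_1.$$
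Since $\log T\le r$, the pigeonhole principle gives $t\in[\ell'/4,\ell'/2]$ with
$$\mathcal E(t+10r')-\mathcal E(t-10r')\le(r^C/\ell)\,\mathcal E(t).\tag{12}$$
Let $\varphi$ be a 1-Lipschitz function with values in $[0,1]$, equal to 1 on $\mathcal Z^t$ and to 0 outside $\mathcal Z^{t+1}$. If $\mathcal Z$ is empty, take $\varphi=0$.

*The estimate.* Where $\varphi<1$, we claim that up to a harmless error
$$\mathfrak h\ge\bar a+\Lambda(\tilde\zeta)+M^3\tau\,1_{\{\text{old }\mathcal B^\ell\}}.\tag{13}$$
Farther than $r$ old units from the holes, this is (5), because $Q$ is nonnegative apart from its $q$ term. The error (10) in $n_x$ is harmless by (9). Near a hole, the part of $\bar a+\Lambda(\tilde\zeta)$ that comes from $a^0+q$ is at most $M^3\cdot\ell^CTM^{-3/2}$, because the background varies on the scale $M$. The holes occupy a fraction at most $\ell^CM^{-3}$ of the volume, so this is harmless too. This proves (13).

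The Euler–Lagrange equation makes $\int\Lambda_x((1-\varphi)\tilde\zeta)\,dx$ harmless. The difference between $(1-\varphi(x))\Lambda_x(\tilde\zeta)$ and $\Lambda_x((1-\varphi)\tilde\zeta)$ is $\Lambda_x((\varphi-\varphi(x))\tilde\zeta)$. It vanishes unless $x$ is within distance 2 of the shell on which $\varphi$ varies.

We bound this difference in two parts. In the part coming from $a^0+q$, the background contributes a factor $r^CM^{-3/2}\sqrt{e'_x}$ and the variation of $\varphi$ a factor $r^C/M$. With the prefactor $M^3$, this gives $r^C\sqrt{e'_x}\,M^{1/2}$ times a local average of $|\tilde\zeta|$. The part coming from the kernel obeys the same bound directly. By (11) and (12), up to a harmless error,
$$\Big|\int(1-\varphi)\Lambda(\tilde\zeta)\Big|\le\tfrac12\mathcal E(t).$$

Let $N_3$ be the largest number of 1-separated old bad points in $\mathcal C\setminus\mathcal Z^{t+2}$. Use $\int\varphi\hat{\mathfrak h}\ge\mathcal E(t)$, together with (13) and the bound $\bar a\le r^CT'$. Up to a harmless error,
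$$\int_{\mathcal C}(\mathfrak h-h^\circ)\ge\tfrac12\mathcal E(t)+\tau N_3-C\tau'\ell'^3N_1-r^CT'\ell'^3N_2.$$
Since $\tau'=T'/\ell'^4$ and $r^C\ll\ell'$, the two negative terms together are at most $\frac14\mathcal E(20r')$. Finally $N\le C(N_1+N_3)$. The integral is therefore at least $\ell^{-C}TN$. □

Distinct components involve disjoint sets of variables $\chi^{\mathcal C}$, and each cube meets the supports of boundedly many components. On $N$ cubes, the expectation of $\exp(\frac12\sum|\chi_i|^2)$ is at most $e^{M^CN}$, because the $\chi_i$ are truncated at $T^2$. Since $M^C\ll T$, the components enter the regrouping bound with negligible $\vartheta$.

### 7. Closing the induction

Polymers made of several objects now contribute at most $CL^{-0.17}$ to the new norm. The only other contributions that are too large come from a single point or a single small old polymer. We move these into the exponent.

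Fix a crystal $g$ with standard axes. Let $\zeta^0$ be the fluctuation field built with these constant axes from untruncated Gaussians. For $U\in\mathfrak B$ put
$$\Phi^g(U)=M^3\!\int\!\rho(x)\,\mathbb E\,F_{Mx}(\iota U+\zeta^0)\,dx-\mathbb E\!\int_{\operatorname{diam}X\le1/10}\!\rho(o(X))\,\mathcal P(dX;\iota U+\zeta^0).$$
The expectations include the old net. In the first term, $H$ acts on $\iota U$ by convolution. In the second, the last argument lists the marks in the chart $g$, and the integrand is zero if one of the relevant marks leaves the chart. Let $\Phi$ be the average of $\Phi^g$ over all translates of $g$. By covariance it is $O$-invariant.

The second term is the Gaussian average of a function bounded by $M^CL^{-0.15}$. It involves at most $M^C$ variables, with covariance at least $M^{-C}$. Its first three derivatives in the mean are therefore at most $M^CL^{-0.15}$.

The chart $g$ can be changed into any of its translates by a translation of length $O(1/L')$. By covariance, this has the same effect as translating $\rho$ and the smooth background by the opposite vector. Hence $\Phi^g(U)\simeq\Phi(U)$ for moderate $U$. This is the point at which we need the invariance of the nets.

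Let $\varkappa(dx)$ be the expected weight of the points and small old polymers centered in $dx$, restricted to $\operatorname{dist}(x,\mathcal B')>R'$. Those centered closer to $\mathcal B'$ never form a polymer alone. Away from $\mathcal B'$, trouble has negligible probability, and the local law of the old marks is within negligible total variation of the Gaussian law just used. By (8),
$$(\rho*\varkappa)(x)\simeq-\Phi(U(x+\cdot))\qquad\text{when }\operatorname{dist}(x,\mathcal B')>R'+1.$$

Multiply the integrand by $1=e^{\int\rho*\varkappa\,dx}\,e^{-\int d\varkappa}$. Expand the second factor into objects supported on the balls $B(x,R')$. As single objects, these cancel exactly the single points and single small old polymers. The first factor adds $\Phi$ to $\bar a$. Its remainder is negligible far from $\mathcal B'$, where we expand it into objects. Near $\mathcal B'$ the remainder is $O(1)$ and goes into the compulsory weights. Constant densities and other negligible terms are treated in the same way. Regrouping gives a local covariant activity with
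$$\|\mathcal P'\|\le CL^{-0.17}\le L'^{-0.15}.$$

It remains to verify (H2). In the old space $\mathfrak B$, the field $H\iota U$ has norm at most $CM^{-3/2}\|U\|$, and its third derivatives are at most $CM^{-7/2}\|U\|$. Hence
$$\|D^3\Phi\|\le CM^{-3/2}L^{-0.1}+M^CL^{-0.15},\qquad\|D^2\Phi(0)\|\le M^CL^{-0.1}.$$
There is no nonzero $O$-invariant linear functional on homogeneous quadratic vector fields. So $DF(0)$ annihilates all polynomials of degree at most 2. Therefore
$$\|D\Phi(0)\|\le CM^{-1/2}L^{-0.09}+M^CL^{-0.1}.$$
On affine fields only the second term is needed.

Put $\Theta(U)=\frac12\mathsf C'[\varepsilon(U)(0)]+q_1(U)+\Phi(U)$. Changing the spacing by a factor $1+\gamma'\sigma$ shifts $U$ by $\sigma$ times the dilation field $\mathrm{id}$. It leaves $\psi'-KU$ unchanged, up to negligible errors. Choose $\sigma=O(M^CL^{-0.1})$ so that $D\Theta(\sigma\,\mathrm{id})$ vanishes on $\mathrm{id}$. By $O$-invariance it then vanishes on all affine fields. This fixes the new spacing.

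Now write
$$\Theta(\sigma\,\mathrm{id}+U)=\text{const}+\tfrac12\mathsf C'[\varepsilon(U)(0)]+q'(U)+F'(U),$$
with $q'$ quadratic, $F'(0)=0$ and $D^2F'(0)=0$. The bounds above give (H2) at the next level. By (6), the new exponent has the form required in (H3). The induction step is complete.

### 8. The first step

Return to the original units. In this step take
$$L=1,\quad\gamma=\beta^{-1/2},\quad M=L_0,\quad T'=L_0^A,\quad T=\ell^5T',\quad\tau=T/\ell^4.$$
Both the old and the new values of $r,\ell,R$ are those of level 0. "Negligible" now means smaller than a fixed power $L_0^{-C_2}$ with $C_2\gg A$. The choices of $n$ and $C_1$ allow this.

*The microscopic form of (2).* Blur the molecules by writing $g_i=\hat g_i\nu_i$. The $\nu_i$ are independent and uniform on $\mathcal NO$, where $\mathcal N$ is a tiny conjugation-invariant neighborhood of the identity. Relative to the Poisson process, the blurred tiles have density proportional to $\mathbb E_\nu\prod J(g_i,g_j)$. For each pair with centers within distance 4, write
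$$J(g_i,g_j)=e^{-V(\hat g_i,\hat g_j)}\big(I(g_i,g_j)+\phi_{ij}\big).$$
Then $|\phi_{ij}|\le e^{\beta}$. Choose first $\mathcal N$ and then $\epsilon$ in Lemma 2 sufficiently small. This makes $\mathbb E[\phi_{ij}\varphi(\nu_i)\varphi'(\nu_j)]$ as small as we wish, uniformly over $|\varphi|,|\varphi'|\le1$ and over the positions.

Call $x$ bad if $\int_{B(x,30)}\mathcal H\ge T$ for the blurred tiles. Let $a_x$ be the average of $\mathcal H$ against $\rho$ scaled by $r$, and define $h$ as before. By Lemma 1, $I=1$ away from $\mathcal B$.

Use (1) and expand in the $\phi_{ij}$. The objects are the chosen pairs, together with the components of $\mathcal B^\ell$, which are compulsory. A component carries its factors $I$ and the weight $\exp(-\int(a-\tau))$. This weight is at most $e^{-cTN}$ when the component meets $N$ cubes.

The cores keep the centers separated, so each tile belongs to boundedly many pairs. Among any $m$ chosen pairs we can select $cm$ with no interaction between different ones. Conditioning on all the other $\nu_i$ gives an arbitrarily small factor for each selected pair. Thus (2) holds, relative to the Poisson process of activity $\tilde z$, with $\|\mathcal P\|$ negligible.

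*From the tiles to level 0.* Regard each tile as a marker of weight 1, marked by the crystal to which it belongs. Steps 4–7 then apply with the following changes.

(i) Away from $\mathcal B$, Lemma 1 identifies the tiles with the sites of a chart. There $a\simeq a^0$, the linearized energy, and $q=F=0$. By Lemma 1, $a^0$ dominates the differences between the rigid motions of adjacent tiles. Lemma 4 follows by applying [21] to the piecewise rigid displacement, whose strain consists of its jumps.

(ii) The symbol $\mathsf A$ is a trigonometric polynomial. By Lemma 1 it dominates
$$c\sum_{j=1}^3\Big(|(e^{i\xi_j}-1)\omega|^2+|(e^{i\xi_j}-1)u-\omega\times\mathbf e_j|^2\Big)-\text{terms of higher order in }\xi$$
near $\xi=0$, and it is positive definite at all other points of the Brillouin zone. Hence it is comparable to $\operatorname{diag}(|\xi|^2,1)$. The proof of Lemma 5 applies, with $\mathsf C'$ given by the energy of affine fields and with $H'$ cut off smoothly at $|\xi|\approx M$. The kernel $\mathsf b$ now lives on the lattice, and Poisson summation replaces quadrature.

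(iii) The variables $\zeta_i$ are indexed by the sites of the background. To define these, consider the points $x\notin\mathcal B'$ that lie within one tenth of a lattice spacing of a point of the background crystal at $x$. Farther than $r'$ new units from $\mathcal B'$, they form separate clumps, whose centroids are the sites. Assign each point within one lattice spacing of a site to the cell of the nearest site.

If a cell contains exactly one tile, within coordinate distance $T$ of the background tile, then $\zeta_i$ is its coordinate. Otherwise $\zeta_i$ is a dummy variable as before, and the contents of the cell come from an auxiliary Poisson process of activity $\tilde z$. The same process supplies the tiles outside all cells. This costs a bounded factor per unit volume. Constant factors per site have a density that is $\simeq$ constant, again by Poisson summation.

(iv) Since $\tau\ell^3=\ell^4T'$, every old bad point is heavy. So there are no holes to fill in Lemma 6.

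(v) All objects already have negligible weight. We take $\Phi=0$ and $s_0=1$.

This proves (H1)–(H3) at level 0, with $F=0$ and negligible $\|\mathcal P\|$, but with the threshold $T_*=L_0^A$ in place of $T_0=M_0^A$.

*Lowering the threshold.* Let $h^*$ and $h$ be the exponents for the thresholds $T_*$ and $T_0$, and let $\mathcal B$ be the bad set for $T_0$. The two exponents agree outside $\mathcal B^\ell$. Consider a component of $\mathcal B^\ell$ containing $N$, and no more, $10r$-separated bad points.

Each of these points contributes at least $T_0/r^C$ to $\int\hat h^*$. This follows from Lemma 4, unless the point is close to the region where $h^*=T_*/\ell^4$, in which case it is immediate. The integral of $h=\tau$ over the component is at most $CT_0N/\ell$. By (3), the factor $\exp(-\int(h^*-h))$ of the component is at most $e^{-T_0N/r^C}$. Regroup with these components as compulsory objects. This gives the hypothesis at level 0 exactly as stated.

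### 9. Long-range order

Starting from the Gibbs measure on the torus, the blur and the kernels of Step 4 define all the levels on one probability space.

We first bound the constant in (2). On a sufficiently large torus there is a periodic crystal whose spacing is arbitrarily close to $s_k$. Restrict the marks to coordinate distance 1 from it. Then $\mathcal B$ is empty and $h\le r^C$.

For such marks the Kotecký–Preiss condition holds:
$$\int_{X'\cap X\ne\emptyset}e^{|X'|}\,|\mathcal P|(dX')\le|X|.$$
By [22, Theorem 1], $\log\Xi$ is then a convergent real cluster sum, bounded by a constant times the volume. The true density is nonnegative and integrates to 1, so the constant in (2) is at most $e^{M^C\mathrm{vol}}$.

For all marks we have $|\Xi|\le e^{\mathrm{vol}}$. By (3), we also have $\int h\ge\frac12\tau\operatorname{vol}(\mathcal B^\ell)-\mathrm{vol}$. Hence
$$\mathbb E\exp\big(\tfrac12\tau\operatorname{vol}(\mathcal B^\ell)\big)\le e^{M^C\mathrm{vol}}.$$
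Jensen's inequality and translation invariance give $\mathbb P(x\in\mathcal B^\ell)\le M^C/\tau$. Therefore
$$\mathbb P\big(\mathcal B\cap B(x,10M)\ne\emptyset\big)\le1/M.\tag{14}$$
The same argument applies to the blurred tiles, with $M=L_0$. There we restrict them to within $\beta^{-1/2}$ of the lattice tiling.

Outside the event in (14), the nearest mark at the next level has moderate coordinates in the chart of the nearest mark at the present level. In the original units, the two crystals then differ near $x$ by at most $\beta^{-1/2}L^{-1/2}T^C$ in position and in angle. These errors are summable over the levels, as are the probabilities $1/M$ and the changes of spacing. All three sums tend to zero as $L_0\to\infty$.

Fix $\eta_0>0$ and take $L_0$ large. Let $g$ be the level-$k$ mark nearest to the origin. For $|x|\le L_k$, the event that there is no bad point near $x$ at level $k$ also makes $g$ close to the mark nearest to $x$. So, for each such $x$ and uniformly in $k$,
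$$\mathbb P(\text{the cell of }g\text{ containing }x\text{ is }\eta_0\text{-matched})\ge1-\eta_0.\tag{15}$$

Let the torus grow, and then let $k\to\infty$, along subsequences. The number of molecules in a bounded set is bounded, the interaction has finite range, and the laws are locally dominated by a Poisson process. So the limit is a joint law of a Gibbs packing and a crystal of spacing $s=\lim s_k$. After enlarging $\eta_0$ slightly, (15) holds for every $x$.

Average this law over translations, and pass to an ergodic component that satisfies (15). Its packing marginal is an ergodic component of a Gibbs measure, and so is Gibbs [23]. The axes of the crystal are now non-random, and we rotate them to be standard. Almost surely, a fraction at least $1-\eta_0$ of the cells is matched.

For $j=1,2,3$ define the Bragg amplitude
$$\mathcal S_j=\lim_{t\to\infty}\frac{s^3}{\operatorname{vol}B(0,t)}\sum_{\text{centers }x\in B(0,t)}e^{2\pi ix_j/s}.$$
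It exists almost surely by the ergodic theorem, and it is within $C\eta_0$ of the corresponding phase of the crystal. Shift the packing by the vector in $[0,s)^3$ that makes all three amplitudes positive. The shift is tail measurable, so the resulting law $\mu$ is Gibbs.

The shift is unchanged when the packing is translated by $s\mathbb Z^3$, so $\mu$ is invariant under that lattice. Almost surely, a fraction at least $1-\eta_0$ of the cells of $s\mathbb Z^3$ is $C\eta_0$-matched. By invariance, each cell is matched with at least this probability. Choose $\eta_0$, $t_0$ and $t_1$ small in terms of $\eta$. This proves (b), with $z_2=e^{\beta-\beta\|f\|_2^2/2}$. □

*Proof of Corollary.* The pressure is finite at every finite activity, and by (a) the low-activity state is invariant under $G$. Under $\mu$ the three Bragg amplitudes are almost surely positive. A translation outside $s\mathbb Z^3$ changes one of their phases, and so changes $\mu$. The same holds for any motion that preserves the axes but not the lattice.

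Suppose that a motion changes the axes. Then the points of the moved lattice equidistribute, modulo $s\mathbb Z^3$, on a coset of a nontrivial closed subgroup of the torus. At most half of them lie within $s/10$ of $s\mathbb Z^3$. For small $\eta$, a packing cannot match a fraction $1-\eta$ of the cells of both lattices. So this motion also changes $\mu$. □

The theorem gives a crystal on an interval of activities, for a specially designed non-convex body. We expect the crystal to persist at higher activities and the melting transition to be of first order, but we have proved neither. The corresponding problem for hard spheres in $\mathbb R^3$ remains open.
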